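\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\head}[1]{\vspace{3mm}\noindent\underline{\bf #1}\ }
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{TA1}{Theorem A1}
\newtheorem*{TA2}{Theorem A2}
\numberwithin{equation}{section}

\begin{document}
\title[Peakon resolution]{On the resolution into peakons and the long time regularity of solutions to the $b$-family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $b>1$ each solution of the $b$-family with finite nonnegative momentum splits into an ordered train of peakons and a remainder. The remainder tends to zero in $H^1(|x|>vt)$ for every $v>0$, and in $H^1(\R)$ in time average. For generic data no average is needed. The proof uses neither integrability nor a conserved energy. It also shows that ordered trains of peakons are stable, and that nonzero smooth solutions with compactly supported nonnegative momentum leave every bounded set of $H^{3/2}(\R)$.
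\end{abstract}

\maketitle

\section{Introduction}

This work deals with the behavior as $t\to\infty$ of solutions to the initial value problem (IVP) for the $b$-family of equations \cite{DHH}, \cite{HS},
\begin{equation}\label{ivp}
\begin{cases}
\p_tu-\p_x^2\p_tu+(b+1)u\p_xu=b\,\p_xu\,\p_x^2u+u\p_x^3u,\quad x,t\in\R,\\
u(x,0)=u_0(x).
\end{cases}
\end{equation}
The equation is understood in the form
\begin{equation}\label{weak}
\p_tu+u\p_xu+\p_x(1-\p_x^2)^{-1}\Big(\frac b2u^2+\frac{3-b}2(\p_xu)^2\Big)=0 .
\end{equation}
For every $b$ it has the peakon solutions $ce^{-|x-ct|}$. The case $b=2$ is the Camassa-Holm (CH) equation and the case $b=3$ is the Degasperis-Procesi (DP) equation. No other member of the family passes the symmetry test for integrability \cite{MN}.

Our point of departure is the following result of Linares, Ponce and Smith.

\begin{TA1}[\cite{LPS}]
Let $b=3$ and $u_0\in H^{1+\delta}(\R)\cap W^{1,\infty}(\R)$, $\delta>0$. The IVP \eqref{ivp} has a unique local strong solution which is continuous in $H^1(\R)$ and bounded in $H^{1+\delta}(\R)\cap W^{1,\infty}(\R)$. If $u_0$ is $C^1$ on an open set $\Omega$, then $u(\cdot,t)$ is $C^1$ on the image of $\Omega$ under the flow of $u$.
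\end{TA1}

Thus no corner is created within the time of existence. For equations of KdV type, the same paper asks whether the way in which regularity passes from the data to the solution depends on integrability. We shall consider both issues for \eqref{ivp} over infinite time intervals.

To a finite nonnegative Borel measure $\mu$ on $\R$ we associate
\[
u[\mu](x)=\int e^{-|x-x'|}\,d\mu(x').
\]
The momentum $(1-\p_x^2)u[\mu]$ is $2\mu$, and we call $M=\mu(\R)=\frac12\int u[\mu]\,dx$ the mass. Let $Y$ be the set of all the functions $u[\mu]$. It is a complete metric space for the norm
\[
\|u\|_*=\|u\|_{H^1(\R)}+\|u\|_{L^1(\R)}.
\]
It contains the multi-peakons with positive amplitudes, and it lies in the class of Theorem A1 when $\delta<1/2$. We recall the global theory in $Y$, which for $b=2$ goes back to \cite{CM}.

\begin{TA2}[\cite{EY}, \cite{Mo2}]
Let $b>1$ and $u_0\in Y$. The IVP \eqref{ivp} has a unique solution $u\in C(\R:H^1(\R))\cap C^1(\R:L^2(\R))$ with values in $Y$ and constant mass. If a sequence of data in $Y$ with bounded masses converges in $H^1(\R)$, so do the solutions at each time. If $u_0\in H^\infty(\R)$, then $u\in C(\R:H^\infty(\R))$.
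\end{TA2}

Holm and Staley \cite{HS} observed numerically that for $b>1$ a smooth hump breaks up into a train of peakons ordered by height, whether or not the equation is integrable (see also \cite{CPKL}). For the CH equation such a resolution was proved by Eckhardt and Teschl \cite{ET} through inverse spectral theory. The multi-peakons of the CH and DP equations were computed in \cite{BSS} and \cite{LS}. For these two equations, orbital stability results were obtained from the conservation laws in \cite{CS}, \cite{EM} and \cite{LL}, and the asymptotic stability of the peakon in $Y$ is due to Molinet \cite{Mo1}, \cite{Mo2}.

For general $b$ the closest result is the rigidity theorem of \cite{Mo2}: a solution in $Y$ which travels to the right and stays uniformly localized for all $t\in\R$ is a peakon. To our knowledge, for $b\ne2,3$ neither the emergence of a peakon from smooth data nor the orbital stability of one peakon had been established.

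Our main result is a soliton resolution theorem for all $b>1$ and all data in $Y$.

\begin{theorem}\label{thm1}
Let $b>1$ and let $u_0\in Y$ have mass $M$. There exist a sequence $c_1\ge c_2\ge\dots>0$ (empty, finite or infinite) with $\sum_jc_j\le M$, and functions $x_j(t)$ with
\[
\lim_{t\to\infty}\frac{x_j(t)}t=c_j,\qquad \lim_{t\to\infty}\big(x_j(t)-x_{j+1}(t)\big)=\infty,
\]
such that the solution of the IVP \eqref{ivp} can be written as
\begin{equation}\label{dec}
u(x,t)=\sum_jc_j\,e^{-|x-x_j(t)|}+\omega(x,t),
\end{equation}
where
\begin{equation}\label{res1}
\lim_{t\to\infty}\|\omega(t)\|_{H^1(|x|>vt)}=0\quad\text{for every } v>0,
\end{equation}
and
\begin{equation}\label{res2}
\lim_{T\to\infty}\frac1T\int_0^T\|\omega(t)\|^2_{H^1(\R)}\,dt=0 .
\end{equation}
Moreover, if $\sum_jc_j=M$, then $\|\omega(t)\|_*\to0$ as $t\to\infty$.
\end{theorem}

The sequence $(c_j)$ is determined by \eqref{res1}. By \eqref{res2}, $\omega(t)\to0$ in $H^1(\R)$ outside a set of times of density zero.

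The same method gives the orbital and asymptotic stability of a peakon, and of any ordered train.

\begin{theorem}\label{thm2}
Let $b>1$, $\bar c_1>\dots>\bar c_K>0$ and $\theta>0$. There exists $\eps>0$ with the following property. If $u_0\in Y$ and
\[
\Big\|u_0-\sum_{j=1}^K\bar c_je^{-|\cdot-a_j|}\Big\|_*\le\eps,\qquad a_j-a_{j+1}\ge1/\eps\quad(j<K),
\]
then there are functions $\xi^j(t)$ such that
\[
\sup_{t\ge0}\Big\|u(t)-\sum_{j=1}^K\bar c_je^{-|\cdot-\xi^j(t)|}\Big\|_*\le\theta .
\]
Moreover, the sequence in Theorem \ref{thm1} has at least $K$ terms, and $|c_j-\bar c_j|\le\theta$ for $j\le K$.
\end{theorem}

As a consequence, the time average in \eqref{res2} can be removed for generic data.

\begin{corollary}\label{cor1}
Let $b>1$. For every $u_0$ in a dense $G_\delta$ subset of $Y$ one has $\sum_jc_j=M$, and hence $\omega(t)\to0$ in $H^1(\R)\cap L^1(\R)$ as $t\to\infty$.
\end{corollary}

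The next corollary identifies the regularity which passes from the data to the solution uniformly in time.

\begin{corollary}\label{cor2}
Let $b>1$ and $0\ne u_0\in Y\cap H^\infty(\R)$. Suppose that $(1-\p_x^2)u_0$ vanishes on a half-line $(x_0,\infty)$ or, more generally, that the sequence $(c_j)$ is not empty. Then the smooth solution $u$ is bounded in $H^\sigma(\R)$ for every $\sigma<3/2$, while for every $\theta\in(0,1)$
\[
\lim_{t\to\infty}\|u(t)\|_{H^{3/2}(\R)}=\lim_{t\to\infty}\|u(t)\|_{C^{1+\theta}(\R)}=\infty .
\]
\end{corollary}

So the appearance of corners in infinite time does not depend on integrability. Our last result shows that the conservation of the speeds, known for the CH and DP multi-peakons, does depend on it.

\begin{theorem}\label{thm3}
Let $b>1$, $b\neq2,3$. There is a three-peakon solution in $Y$ whose largest asymptotic speeds as $t\to+\infty$ and as $t\to-\infty$ are different.
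\end{theorem}

\noindent\underline{\bf Remarks.}
\begin{enumerate}
\item For $0\le b<1$ smooth solutions conserve the $L^{1/b}$ norm of the momentum, so no peakon can emerge from a smooth compactly supported momentum. The threshold $b=1$ is the one observed in \cite{HS}.
\item Nonpositive momenta are covered by the symmetry $u\mapsto-u(-x,t)$. Momenta which change sign are not treated here. They may lead to breakdown in finite time; see \cite{LYY} for the sharp criterion when $b=3$.
\item The region in \eqref{res1} is analogous to the one used for generalized KdV solitons in \cite{MM}. For $b\ne2,3$ we do not know whether $\omega(t)\to0$ in $H^1(\R)$ for every $u_0\in Y$ with no exceptional set of times.
\end{enumerate}

The proofs rest on the fact that, if $u(t)=u[\mu_t]$ and $\xi(t)$ is any characteristic, then
\begin{equation}\label{key}
\int_{x\le\xi(t)}\big(1-e^{x-\xi(t)}\big)^{b-1}\,d\mu_t(x)\quad\text{is nonincreasing in } t .
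\end{equation}
With this weight the mass ahead of $\xi$ drops out of the derivative. When there is no mass ahead, \eqref{key} forces a peakon to form at $\xi$. (Monotonicity at the right end of the support of the momentum was used in \cite{Mo1}, \cite{Mo2} for the jump of $\p_xu$.) In general a wave overtakes the characteristics, so we follow it by jumping from one to another. The jumps are controlled by the mirror image of \eqref{key}, corrected by a quadratic term in the spirit of Glimm's interaction potential \cite{G}.

Section 2 contains the monotonicity formulas. Theorem \ref{thm1} is proved in Section 3, Theorem \ref{thm2} and the two corollaries in Section 4, and Theorem \ref{thm3} in Section 5.

\section{Monotone quantities along the characteristics}

We write
\[
\beta=b-1>0,\qquad \beta_-=\min(1,\beta),\qquad\beta_+=\max(1,\beta).
\]
By the scaling $u\mapsto\lambda u(x,\lambda t)$ we may assume from now on that $M\le1$. In this section $C$ depends only on $b$. We shall use that
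\begin{equation}\label{norms}
|\p_xu[\mu]|\le u[\mu]\le\mu(\R),\quad \|u[\mu]\|_*\le4\mu(\R),\quad \|u[\mu]\|_{H^1}^2=2\int u[\mu]\,d\mu ,
\end{equation}
and that $a\mapsto e^{-|\cdot-a|}$ is uniformly continuous for the norm $\|\cdot\|_*$.

\head{Particles.} Let $u_0=u[\mu_0]$. For $\alpha\in\R$ consider the system
\begin{equation}\label{lag}
\begin{split}
\dot X(\alpha)&=\int e^{-|X(\alpha)-X(\alpha')|}\,p(\alpha')\,d\mu_0(\alpha'),\\
\dot p(\alpha)&=\beta\,p(\alpha)\int\sgn(\alpha-\alpha')\,e^{-|X(\alpha)-X(\alpha')|}\,p(\alpha')\,d\mu_0(\alpha'),
\end{split}
\end{equation}
with $X(\alpha)=\alpha$ and $p(\alpha)=1$ at $t=0$, and $\sgn0=0$. This is a locally Lipschitz ODE for the pair of bounded Borel functions $(X-\alpha,p)$. One has $p>0$, and $\int p\,d\mu_0=M$ by antisymmetry, so the solution is global.

Let $\mu_t$ be the image of $p\,\mu_0$ under $X$, and $u(t)=u[\mu_t]$. Then $X$ is the flow of the Lipschitz field $u$. Its trajectories, called characteristics or particles, never meet. For bounded $\varphi\in C^1$ with bounded derivative,
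\begin{equation}\label{test}
\frac d{dt}\int\varphi\,d\mu_t=\int\varphi'u\,d\mu_t+\beta\iint_{x'<x}e^{x'-x}\big(\varphi(x)-\varphi(x')\big)\,d\mu_td\mu_t .
\end{equation}
This says that $m=2\mu_t$ solves $\p_tm+\p_x\big(um+\frac\beta2(u^2-(\p_xu)^2)\big)=0$, which is \eqref{weak}. Since $u$ belongs to the class in Theorem A2, it is the solution given there. The system is invariant under $(x,t)\mapsto(-x,-t)$.

For a base point $\xi\in\R$ we define
\[
s(\xi,t)=\mu_t((\xi,\infty)),\quad A(\xi,t)=\int_{x\le\xi}e^{x-\xi}d\mu_t,\quad B(\xi,t)=\int_{x>\xi}e^{\xi-x}d\mu_t ,
\]
so that $u=A+B$. A dot will denote the derivative when $\xi$ follows a characteristic. By \eqref{lag},
\begin{equation}\label{sdot}
\dot s=\beta AB\ge0 .
\end{equation}
As the characteristics move to the right, $s(\xi,t)$ is also nondecreasing in $t$ for fixed $\xi$.

\head{The functionals.} To a point $x$ we attach
\[
z=e^{-|x-\xi|},\qquad w=1-z .
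\]
For two points on the same side of $\xi$, the index $1$ refers to the one nearer to $\xi$ and the index $2$ to the other. We put $\kappa=w_1z_2w_2^{\beta-1}$. Here and below, a product containing the factor $w_1$ is zero when $w_1=0$. Note that $\kappa\le z_2w_2^\beta$. For $\gamma>0$ we define the following functions of $(\xi,t)$:
\begin{gather*}
L_\gamma=\int_{x\le\xi}w^\gamma d\mu_t,\qquad J_\gamma=L_\gamma-L_{\gamma+1}=\int_{x\le\xi}zw^\gamma d\mu_t,\\
G=M-L_\beta,\qquad R=\int_{x>\xi}w^\beta d\mu_t,\\
Q_-=\iint_{x,x'\le\xi}\kappa\,d\mu_td\mu_t,\qquad Q_+=\iint_{x,x'>\xi}\kappa\,d\mu_td\mu_t .
\end{gather*}
Each $L_\gamma$ is nondecreasing in $\xi$, so $G$ is nonincreasing in $\xi$. We set $s=A=G=0$ at $\xi=+\infty$. Since $\beta_-z\le1-w^\beta\le\beta_+z$,
\begin{equation}\label{GA}
s+\beta_-A\le G\le s+\beta_+A .
\end{equation}

\begin{lemma}\label{dyn}
Along any characteristic,
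\begin{gather}
C^{-1}Q_-\le\dot G\le CQ_-,\qquad 0\le\dot R\le CQ_+,\label{d1}\\
\dot J_{\beta-1}\le-C^{-1}AJ_{\beta-1}+CQ_-\qquad\text{if }\beta>1,\label{d2}\\
\dot L_{\beta+1}\ge C^{-1}AJ_{\beta+1}-CQ_-,\label{d3}\\
|\dot A|\le(1+\beta)A,\qquad|\dot Q_\pm|\le CQ_\pm,\qquad|\dot J_{\beta+1}|\le CJ_{\beta+1}.\label{d4}
\end{gather}
Moreover, for every $d\in(0,\infty]$,
\begin{equation}\label{d5}
\dot Q_+\ge\big(\beta_-A-C\mu_t((\xi,\xi+d])\big)Q_+-Ce^{-d}.
\end{equation}
\end{lemma}

\begin{proof}
For a particle at $x\ne\xi$ the rates $\dot z/z$, $\dot w/w$ and $\dot p/p$ are linear in $\mu_t$. Suppose that a part $\nu$ of $\mu_t$ satisfies $u[\nu]\le\theta$ between $\xi$ and $x$. By \eqref{norms} and the inequality $z|x-\xi|\le w$, its contributions to these rates have modulus at most
\begin{equation}\label{rates}
\theta,\quad\theta\quad\text{and}\quad\beta\theta,
\end{equation}
respectively. A particle at $\xi$ has $w=0$ at all times. Taking $\nu=\mu_t$ and $\theta=1$ we obtain \eqref{d4}, and we may differentiate under the integral sign in the variable $\alpha$.

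For a particle at $x<\xi$,
\[
\frac1p\frac d{dt}(w^\gamma p)=\gamma w^{\gamma-1}z\,\big(u(\xi)-u(x)\big)+\beta w^\gamma\int\sgn(x-x')e^{-|x-x'|}d\mu_t(x').
\]
The mass in $(\xi,\infty)$ generates the field $Bz$ behind $\xi$, and so contributes $-(\beta-\gamma)Bzw^\gamma$. For two points behind $\xi$, the contributions of the farther one to the nearer one, and of the nearer one to the farther one, are
\[
-\gamma z_2w_1^\gamma+\beta\frac{z_2}{z_1}w_1^\gamma\qquad\text{and}\qquad
\gamma\frac{z_2}{z_1}w_2^{\gamma-1}(z_1^2-z_2)-\beta\frac{z_2}{z_1}w_2^\gamma .
\]
We add them and use $z_2-z_1^2=(1+z_1)w_1-w_2$. This gives
\begin{equation}\label{Ldot}
\begin{split}
\dot L_\gamma=&-(\beta-\gamma)BJ_\gamma\\
&-\frac12\iint_{x,x'\le\xi}\frac{z_2}{z_1}\Big[(\beta-\gamma)(w_2^\gamma-w_1^\gamma)+\gamma w_1w_2^{\gamma-1}h\Big]d\mu_td\mu_t,
\end{split}
\end{equation}
where $h=1+z_1-w_2^{1-\gamma}w_1^\gamma$. From $w_1^{\gamma+1}\le w_2^{1-\gamma}w_1^\gamma\le1$ we get
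\[
z_1\le h\le(\gamma+2)z_1 .
\]
The choice $\gamma=\beta$ proves the first part of \eqref{d1}. The second part follows by the symmetry $(x,t)\mapsto(-x,-t)$.

The function $1-\tau^\gamma+\tau$ has a positive minimum $k_\gamma$ on $[0,1]$. Also $z_2w_2^\gamma\ge z(x')z(x)w(x)^\gamma$ for either order of $x$ and $x'$. Hence
\[
\iint_{x,x'\le\xi}z_2\big(w_2^\gamma-w_1^\gamma+w_1w_2^{\gamma-1}\big)\,d\mu_td\mu_t\ge k_\gamma AJ_\gamma .
\]
If $\beta>1$, then \eqref{Ldot} gives $\dot L_{\beta-1}\le-C^{-1}AJ_{\beta-1}$, and \eqref{d2} follows because $\dot J_{\beta-1}=\dot L_{\beta-1}+\dot G$. With $\gamma=\beta+1$ we obtain \eqref{d3}, since $w_1z_2w_2^\beta\le\kappa$.

Finally, consider two particles at $\xi<x_1\le x_2$ and the logarithmic derivative of
\[
\kappa\,p_1p_2=(w_1p_1)\,(z_2w_2^{\beta-1}p_2).
\]
The mass in $(-\infty,\xi]$ generates the field $Az$ ahead of $\xi$. It contributes $Aw$, $-Az$ and $\beta Az$ to $\dot z/z$, $\dot w/w$ and $\dot p/p$. Its total contribution is therefore
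\[
(\beta-1)Az_1+A\ge\beta_-A .
\]
By \eqref{rates}, the mass in $(\xi,\xi+d]$ contributes at most $C\mu_t((\xi,\xi+d])$ in modulus, and the mass beyond $\xi+d$ at most $Ce^{-d}/z_2$. Since $\kappa\le z_2$, integration gives \eqref{d5}.
\end{proof}

Next we move the base point at a fixed time, which we omit from the notation.

\begin{lemma}\label{stat}
Let $r>0$ and $\xi'=\xi+r$.
\begin{enumerate}
\item[(a)] If $\beta\le1$, then $G(\xi)-G(\xi')\le r^\beta$. If $\beta>1$, then for every $\theta>0$
\begin{gather*}
G(\xi)-G(\xi')\le C\big(r^\beta+rJ_{\beta-1}(\xi)\big),\\
J_{\beta-1}(\xi')\le(1+\theta)J_{\beta-1}(\xi)+C_\theta\, r^{\beta-1}.
\end{gather*}
\item[(b)] Let $\lambda>0$, $H=R-\lambda Q_+$ and $d\in(0,\infty]$. If $4\lambda\,\mu((\xi,\xi+d])\le\beta_-$, then
\begin{gather*}
H(\xi')\le H(\xi)+\lambda e^{-d},\\
H(\xi)\ge\frac12\int_{(\xi,\xi+d]}w^\beta d\mu+s(\xi+d)-(\beta_++\lambda)e^{-d}.
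\end{gather*}
\item[(c)] If $r\le1$, then $r^\beta\mu([\xi+r,\xi+1])^2\le CQ_+(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $z',w'$ correspond to the base point $\xi'$. For $x\le\xi$ one has $z'\le z$ and $w'\le w+zr$. For $\xi<x\le\xi'$ one has $w'\le r$. Now $(w+zr)^\beta-w^\beta$ is at most $r^\beta$ if $\beta\le1$, and at most $C(r^\beta+rzw^{\beta-1})$ if $\beta>1$. In the latter case also $(w+r)^{\beta-1}\le(1+\theta)w^{\beta-1}+C_\theta r^{\beta-1}$. It remains to integrate.

(b) Put $\bar m=\mu((\xi,\xi+d])$. The pairs with $x_2>\xi+d$ contribute at most $e^{-d}$ to $Q_+(\xi)$. For any other pair, regard $\kappa$ and $w_2^\beta$ as functions of the base point $\zeta$, extended continuously by zero to $\zeta\ge x_1$ and to $\zeta\ge x_2$ respectively. For $\zeta<x_1$,
\[
-\p_\zeta\kappa=z_1z_2w_2^{\beta-1}-\kappa+(\beta-1)w_1z_2^2w_2^{\beta-2}
\le\beta_+z_2w_2^{\beta-1}=-\beta_-^{-1}\p_\zeta(w_2^\beta).
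\]
Integrating in $\zeta$ and then over the pairs, we find
\[
Q_+(\xi)-Q_+(\xi')\le2\beta_-^{-1}\bar m\,\big(R(\xi)-R(\xi')\big)+e^{-d}.
\]
This proves the first inequality, because $R(\xi)\ge R(\xi')$. The second follows from $w^\beta\ge1-\beta_+z$ and
\[
Q_+(\xi)\le2\bar m\int_{(\xi,\xi+d]}w^\beta d\mu+e^{-d}.
\]

(c) Let $m_i$, $i\ge0$, be the mass of the set where $2^ir\le x-\xi<2^{i+1}r$ and $x-\xi\le1$. For two points of this set, $\kappa\ge C^{-1}(2^ir)^\beta$. Hence $r^\beta\sum_i2^{i\beta}m_i^2\le CQ_+$, and the Cauchy-Schwarz inequality finishes the proof.
\end{proof}

\section{Resolution into peakons}

\head{Following a wave.} Let $\sigma>0$ and $s(x_0,t_0)\le\sigma$. Put $t_n=t_0+n$ and $I_n=[t_n,t_{n+1}]$. Let $\xi_0$ be the characteristic through $(x_0,t_0)$, restricted to $I_0$. Given $\xi_{n-1}$, let $r_n\ge0$ be the least number such that
\[
s(\xi_{n-1}(t_n)+r_n,t_n)\le\sigma,
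\]
and let $\xi_n$ be the characteristic through this point, restricted to $I_n$. The function $\xi$ equal to $\xi_n$ on each $[t_n,t_{n+1})$ will be called the \emph{tracking curve} from $(x_0,t_0)$ at level $\sigma$.

The following proposition is the main estimate. In it, $S$ stands for the mass of the waves that are already far ahead.

\begin{proposition}\label{track}
For each $a\in(0,1]$ there are $\delta,\eta,\eps_0\in(0,1)$ and $C$, depending only on $a$ and $b$, such that the following holds. Let $0<\eps\le\eps_0$, $S\ge0$, and
\[
|s(x_0,t_0)-S|\le\eps,\qquad A(x_0,t_0)\ge a .
\]
Let $\xi$ be the tracking curve from $(x_0,t_0)$ at level $S+\eta$. Let $d_n\in(0,\infty]$ satisfy $\sum_{n\ge0}e^{-d_n}\le\eps$, and suppose that for some $N\ge0$
\begin{equation}\label{H}
s(\xi_n(t)+d_n,t)\ge S-\eps\qquad\text{for } t\in I_n,\ \ n<N .
\end{equation}
Then
\begin{gather}
A\ge\delta\quad\text{and}\quad G\ge G(x_0,t_0)-C\eps^{1/\beta_+}\quad\text{along }\xi_n,\ n\le N,\label{t1}\\
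R\le S+C\eps\quad\text{along }\xi_n,\ n<N,\qquad\text{and}\qquad\sum_{n=1}^Nr_n^\beta\le C\eps .\label{t2}
\end{gather}
If \eqref{H} holds for every $N$, then $G$ and $R$ have limits along $\xi$ as $t\to\infty$, and
\begin{equation}\label{t3}
\sum_{n\ge0}\ \sup_{t\in I_n}\,(Q_++Q_-+J_{\beta+1})(\xi_n(t),t)<\infty .
\end{equation}
\end{proposition}

\begin{proof}
We take $\delta=e^{-1-\beta}\beta_-a/(2\beta_+)$ and argue by induction on $N$. The case $N=0$ follows from \eqref{d1} and \eqref{d4}. Let $N\ge1$ and assume that $A\ge\delta$ along $\xi_n$ for $n<N$. This is the only part of the induction hypothesis that we use, so the constants will not depend on $N$. We shall choose $\lambda$ large, then $\eta$ small, then $\eps_0\le\eta$ small.

\head{Step 1.} The mass ahead of the curve.

For $n<N$ and $t\in I_n$ let $\bar m=\mu_t((\xi_n,\xi_n+d_n])$. By \eqref{H}, along $\xi_n$,
\[
\bar m\le s-S+\eps,\qquad B\le\bar m+e^{-d_n}\le s-S+2\eps .
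\]
At time $t_n$ we have $s\le S+\eta$. So \eqref{sdot} and Gronwall's inequality give $\bar m\le3e^\beta\eta$ on $I_n$.

Let $H=R-\lambda Q_+$. If $\lambda$ is a large multiple of $1/\delta$ and $\eta$ is small, then \eqref{d1} and \eqref{d5} yield
\begin{equation}\label{Hdot}
\dot H\le-Q_++Ce^{-d_n}\qquad\text{along }\xi_n .
\end{equation}
For small $\eta$, Lemma \ref{stat}(b) applies as well. In particular the jump at $t_{n+1}$ raises $H$ by at most $\lambda e^{-d_n}$. Initially $H\le s\le S+\eps$. Combining these facts with the lower bound in Lemma \ref{stat}(b), we get for $t\in I_n$, $n<N$,
\begin{equation}\label{ahead}
\frac12\int_{(\xi_n,\xi_n+d_n]}w^\beta d\mu_t+\big(s(\xi_n+d_n,t)-S+\eps\big)+\int_{t_0}^tQ_+\,dt'\le C\eps .
\end{equation}
The three terms on the left are nonnegative. Therefore $R\le S+C\eps$, and
\[
s(\xi_n+1,t)\le S+C\eps\le S+\eta/2 .
\]
Thus $r_{n+1}\le1$. If $r_{n+1}>0$, its minimality shows that at time $t_{n+1}$ the interval $[\xi_n+r_{n+1},\xi_n+1]$ has mass at least $\eta/2$. By Lemma \ref{stat}(c) and \eqref{d4},
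\[
r_{n+1}^\beta\le CQ_+(\xi_n(t_{n+1}),t_{n+1})\le C\int_{I_n}Q_+\,dt .
\]
Summing and using \eqref{ahead} we obtain \eqref{t2}.

\head{Step 2.} The mass left behind.

Let $\ell_n\ge0$ be the decrease of $G$ at the jump $r_n$. Put $\Lambda=\sum_{n=1}^N\ell_n$ and $e_n=\int_{I_n}Q_-\,dt$. Since $0\le G\le1$, \eqref{d1} gives
\begin{equation}\label{diss}
\sum_{n<N}e_n\le C(1+\Lambda).
\end{equation}
If $\beta\le1$, then $\Lambda\le C\eps$ by Lemma \ref{stat}(a) and \eqref{t2}.

Let $\beta>1$ and $j_n=J_{\beta-1}(\xi_{n-1}(t_n),t_n)$. We use \eqref{d2}, the bound $A\ge\delta$, and Lemma \ref{stat}(a) with $\theta$ small. We find $\rho\in(0,1)$, depending only on $a$ and $b$, such that
\[
j_{n+1}\le\rho j_n+C(r_n^{\beta-1}+e_n)\qquad\text{for }1\le n<N .
\]
Since $j_1\le1$,
\[
j_n\le\rho^{n-1}+C\sum_{1\le i<n}\rho^{n-1-i}(r_i^{\beta-1}+e_i).
\]
Now $\ell_n\le C(r_n^\beta+r_nj_n)$, $r_nr_i^{\beta-1}\le r_n^\beta+r_i^\beta$, and $r_n\le C\eps^{1/\beta}$. Hence
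\[
\Lambda\le C\eps+C\eps^{1/\beta}\Big(1+\sum_{n<N}e_n\Big)\le C\eps^{1/\beta}(1+\Lambda).
\]
So in both cases $\Lambda\le C\eps^{1/\beta_+}$ if $\eps_0$ is small. Together with \eqref{d1}, this proves the bound for $G$ in \eqref{t1}.

\head{Step 3.} Conclusion.

At the point $(\xi_N(t_N),t_N)$, \eqref{GA} gives
\[
\beta_+A\ge G-s\ge(S-\eps+\beta_-a-C\eps^{1/\beta_+})-(S+\eta)\ge\beta_-a/2 .
\]
By \eqref{d4}, $A\ge\delta$ along $\xi_N$. This closes the induction.

Suppose now that \eqref{H} holds for all $N$. By \eqref{ahead} and \eqref{diss}, $Q_\pm$ are integrable in time along $\xi$. The bounded function $L_{\beta+1}$ does not decrease at the jumps, so \eqref{d3} shows that $J_{\beta+1}$ is integrable too. Then \eqref{d4} gives \eqref{t3}. The functions $G$ and $H$ are bounded, and monotone up to summable errors, so they converge. Since $Q_+\to0$, so does $R$.
\end{proof}

\head{Extraction of one peakon.} A \emph{barrier} is a pair $(y,S)$, where $y(t)\in\R\cup\{+\infty\}$ is defined for large $t$, such that
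\[
\lim_{t\to\infty}s(y(t),t)=S,\qquad\sum_{n\ \mathrm{large}}\ \sup_{n\le t\le n+1}A(y(t),t)<\infty .
\]
For example, $(+\infty,0)$ is a barrier. The next lemma shows that mass which does not concentrate moves slowly.

\begin{lemma}\label{slow}
Let $(y,S)$ be a barrier and $0<\sigma\le\theta$. Suppose that for all large $t$
\begin{equation}\label{small}
A(x,t)\le\theta\qquad\text{whenever } x\le y(t)\text{ and } s(x,t)\le S+\sigma .
\end{equation}
Then $s(C_0\theta t,t)\le S+\sigma$ for all large $t$, where $C_0=4+8\beta$.
\end{lemma}

\begin{proof}
We may assume $S+\sigma<M$. Take $\chi\in C^1(\R)$ with $0\le\chi'\le4/\sigma$, equal to $0$ on $(-\infty,S+\sigma/3]$ and to $1$ on $[S+2\sigma/3,\infty)$. Let $x_-(t)$ and $x_+(t)$ be the least points where $s\le S+2\sigma/3$ and where $s\le S+\sigma/3$. The probability measure $\pi_t$ defined by $\pi_t((x,\infty))=\chi(s(x,t))$ is supported in $[x_-,x_+]$. We claim that $\Psi(t)=\int x\,d\pi_t$ satisfies
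\begin{equation}\label{psi}
\Psi'(t)=\int u\,d\pi_t+\beta\int\chi'(s)AB\,dx .
\end{equation}
Indeed, let $s^h(x)$ be the value of $s$ at time $t+h$ on the characteristic through $(x,t)$, and define $\pi^h$ by $\pi^h((x,\infty))=\chi(s^h(x))$. For small $|h|$ these measures are supported in a fixed compact set, and they converge weakly to $\pi_t$ as $h\to0$. The measure $\pi_{t+h}$ is the image of $\pi^h$ under the flow. Hence
\[
\Psi(t+h)-\Psi(t)=h\int u\,d\pi_t+o(h)+\int\big(\chi(s^h)-\chi(s)\big)\,dx,
\]
and \eqref{psi} follows from \eqref{sdot} by dominated convergence.

For large $t$ we have $|s(y,t)-S|\le\sigma/6$. So $x_+\le y$,
\[
\mu_t((x_-,y])\le\sigma\qquad\text{and}\qquad\mu_t([x_+,y])\ge\sigma/6 .
\]
The last bound gives $e^{x_+-y}\le6A(y,t)/\sigma\le\sigma$ for large $t$. We split $B$ into the contributions of the mass up to $y$ and beyond $y$, and obtain
\[
B\le2\sigma\ \text{ on }[x_-,x_+],\qquad\int_{x_-}^{x_+}B\,dx\le2\sigma .
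\]
On $[x_-,x_+]$ we also have $A\le\theta$, by \eqref{small}. Thus $\Psi'\le(3+8\beta)\theta$, and $x_-(t)\le\Psi(t)\le C_0\theta t$ for large $t$.
\end{proof}

\begin{proposition}\label{extract}
Let $(y,S)$ be a barrier. Then one of the following holds.
\begin{enumerate}
\item[(a)] $\limsup_{t\to\infty}s(vt,t)\le S$ for every $v>0$.
\item[(b)] There exist $c>0$ and a function $\xi(t)$ such that $(\xi-1,S+c)$ is a barrier, $\xi(t)/t\to c$, $y(t)-\xi(t)\to\infty$, and for every $\rho>0$
\begin{equation}\label{conc}
s(\xi(t)+\rho,t)\to S,\qquad s(\xi(t)-\rho,t)\to S+c .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that for every $\theta>0$ there is $\sigma>0$ such that \eqref{small} holds for large $t$. Since $\sigma$ may be decreased at will, Lemma \ref{slow} gives (a).

Otherwise there is $a>0$ such that, for every $\eps>0$, one can find arbitrarily large times $t_0$ and points $x_0\le y(t_0)$ with
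\[
s(x_0,t_0)\le S+\eps,\qquad A(x_0,t_0)\ge a .
\]
Let $\delta,\eta,\eps_0$ be given by Proposition \ref{track}, and fix $\eps\le\eps_0$ small in terms of $a$ and $b$. Define $d_n$ by
\[
e^{-d_n}=\delta^{-1}\sup_{t\in I_n}A(y(t),t).
\]
We take $t_0$ so large that $\sum e^{-d_n}\le\eps$ and $|s(y(t),t)-S|\le\eps$ for $t\ge t_0$. In particular $|s(x_0,t_0)-S|\le\eps$. Let $\xi$ be the tracking curve from $(x_0,t_0)$ at level $S+\eta$.

We claim that $\xi_n+d_n\le y$ on $I_n$ for all $n$. Assume this for $n<N$. Then \eqref{H} holds. By \eqref{t1} and \eqref{GA}, on $I_N$,
\[
G(\xi_N,t)\ge S+\beta_-a/2>S+(1+\beta_+)\eps\ge G(y,t).
\]
Hence $\xi_N<y$, and
\[
\delta e^{\xi_N-y}\le A(\xi_N,t)\,e^{\xi_N-y}\le A(y,t)\le\delta e^{-d_N}.
\]
This proves the claim. Thus $y-\xi\to\infty$ and \eqref{H} holds for every $N$.

Let $G_\infty$ and $R_\infty$ be the limits of $G$ and $R$ along $\xi$. By \eqref{t3}, $Q_\pm\to0$, so
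\[
\mu_t\big(\{\rho\le|x-\xi(t)|\le\rho'\}\big)\to0\qquad\text{for all }0<\rho<\rho'<\infty .
\]
Since $w^\beta$ tends to $0$ as $x\to\xi$ and to $1$ as $|x-\xi|\to\infty$, it follows that for every $\rho>0$
\[
s(\xi+\rho,t)\to R_\infty,\qquad s(\xi-\rho,t)\to G_\infty .
\]
We have $c:=G_\infty-S\ge\beta_-a/2$ and $S\le R_\infty\le S+C\eps$.

Suppose that $R_\infty>S$. Put $\sigma=(R_\infty-S)/2$ and $\theta=\delta/(2C_0)$, so that $2\sigma<\theta$ for small $\eps$. The points $x\le y$ with $s(x,t)\le S+\sigma$ satisfy $x-\xi\to\infty$ uniformly as $t\to\infty$. At such points
\[
A(x,t)\le e^{\xi+1-x}+\mu_t((\xi+1,y])=2\sigma+o(1).
\]
So \eqref{small} holds, and $s(\delta t/2,t)\le S+\sigma$ for large $t$ by Lemma \ref{slow}. But $u\ge A\ge\delta$ along $\xi$, so $\xi(t)\ge\delta t/2$ for large $t$. Hence $\liminf s(\delta t/2,t)\ge R_\infty=S+2\sigma$, a contradiction. This proves \eqref{conc}.

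By \eqref{conc}, $u(\xi(t),t)\to c$. Since $r_n\to0$, we get $\xi(t)/t\to c$. Finally $A(\xi-1,t)\le CJ_{\beta+1}(\xi,t)$, so $(\xi-1,S+c)$ is a barrier by \eqref{t3}.
\end{proof}

\head{Proof of Theorem \ref{thm1}.}
\vspace{2mm}

We start from the barrier $(y_0,S_0)=(+\infty,0)$ and apply Proposition \ref{extract} repeatedly, stopping if (a) occurs. This produces numbers $c_j>0$, functions $x_j(t)$, and barriers
\[
y_k=x_k-1,\qquad S_k=c_1+\dots+c_k\le M .
\]
We set $x_j(t)=0$ at the times $t\ge0$ where it has not been defined. We have $x_j/t\to c_j$ and $x_j-x_{j+1}\to\infty$, so $c_j\ge c_{j+1}$.

Let $\nu_t^k$ be the restriction of $\mu_t$ to $\{x\le y_k(t)\}$. By \eqref{conc}, for $0<\rho<1$ the mass within distance $\rho$ of $x_j$ tends to $c_j$, and the rest of the mass in $(y_k,\infty)$ tends to zero. Defining $\omega$ by \eqref{dec}, we obtain from \eqref{norms}
\begin{equation}\label{rem}
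\limsup_{t\to\infty}\big\|\omega(t)-u[\nu^k_t]\big\|_*\le4\sum_{j>k}c_j .
\end{equation}
As $\nu_t^k(\R)\to M-S_k$, this proves the last assertion of the theorem.

Fix $v>0$. If the process stops, let $k$ be its last index. If not, then $c_j\to0$, and we let $k$ be any index with $c_k<v/2$. In both cases $\nu_t^k((vt/2,\infty))\to0$. Also $\mu_t((-\infty,-vt/2])\le\mu_0((-\infty,-vt/2])$, because $s$ is nondecreasing in time. Therefore
\begin{equation}\label{cone}
\nu_t^k(\{|x|>vt/2\})\to0 .
\end{equation}
The mass in $|x|\le vt/2$ generates a field which is exponentially small in $H^1(|x|>vt)$. So $u[\nu_t^k]\to0$ in this norm. Now \eqref{res1} follows from \eqref{rem}, letting $k\to\infty$ in the infinite case.

To prove \eqref{res2} we use \eqref{test} with $\varphi$ nondecreasing, $0\le\varphi\le3vT$, and $\varphi'=1$ on $[-vT,vT]$. The double integral is nonnegative, so
\[
\int_0^T\int_{|x|\le vT}u\,d\mu_t\,dt\le3vT .
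\]
By \eqref{norms}, $\|u[\nu_t^k]\|^2_{H^1}\le2\int u\,d\nu_t^k$. Using \eqref{cone} and $u\le1$, we conclude that
\[
\limsup_{T\to\infty}\frac1T\int_0^T\|u[\nu_t^k]\|_{H^1(\R)}^2\,dt\le6v .
\]
We combine this with \eqref{rem}, let $k\to\infty$ in the infinite case, and then let $v\to0$.\qed

\section{Stability, generic data and loss of regularity}

\head{Proof of Theorem \ref{thm2}.}
\vspace{2mm}

Put $S_j=\bar c_1+\dots+\bar c_j$ and $S_0=0$. By scaling we may assume $S_K<1$. In this proof $o(1)$ denotes a quantity which tends to zero with $\eps$, uniformly in $u_0$, in the $a_j$, and in time.

Testing the hypothesis against smooth bump functions, we find $\rho_0=o(1)$ such that $\mu_0([a_j-\rho_0,a_j+\rho_0])=\bar c_j+o(1)$. Also $M=S_K+o(1)$. Hence at the point $(a_j+\rho_0,0)$
\[
s=S_{j-1}+o(1),\qquad G\ge S_j-o(1),\qquad A\ge\bar c_K/2 .
\]
Let $\eta$ be given by Proposition \ref{track} for $a=\bar c_K/2$. Let $\xi^j$ be the tracking curve from this point at level $S_{j-1}+\eta$. Choose $g>0$ with $\bar c_{j-1}-\bar c_j\ge2g$ for $2\le j\le K$. We shall prove by induction that for all $n\ge0$
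\begin{equation}\label{gap}
\xi^{j-1}(n)-\xi^j(n)\ge1/\eps+gn,\qquad2\le j\le K .
\end{equation}

This holds for $n=0$. Assume it for $n<N$, and put $d_n=(1/\eps+gn-1)/2$. Then $\sum e^{-d_n}=o(1)$. As $0\le u\le1$, we have $\xi^{j-1}_n-\xi_n^j\ge2d_n$ on $I_n$ for $n<N$. We claim that for each $j$
\begin{equation}\label{each}
G\ge S_j-o(1)\quad\text{and}\quad R\le S_{j-1}+o(1)\quad\text{along }\xi^j_n,\ n<N,
\end{equation}
and that each of the first $N$ jumps of $\xi^j$ is $o(1)$. For $j=1$ this is Proposition \ref{track} with $S=0$, where \eqref{H} is trivial. If the claim holds for $j-1$, then on $I_n$
\[
s(\xi_n^j+d_n,t)\ge s(\xi_n^{j-1}-d_n,t)\ge G(\xi_n^{j-1},t)-\beta_+e^{-d_n}\ge S_{j-1}-o(1).
\]
So Proposition \ref{track} applies to $\xi^j$, with $S=S_{j-1}$ and with a small parameter which is $o(1)$ and independent of $N$. The claim follows.

Let $k(x)=1-(1-e^{-|x|})^\beta$. By \eqref{each},
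\[
\int k(x-\xi_n^j)\,d\mu_t=G-R\ge\bar c_j-o(1).
\]
Summing in $j$ gives $\int\big(1-\sum_jk(x-\xi_n^j)\big)d\mu_t\le o(1)$. Since the curves are far apart, the integrand is at least $-o(1)$. For fixed $\rho>0$ it is bounded below by a positive constant outside the $\rho$-neighborhoods of the points $\xi^j_n$. Thus the mass outside these neighborhoods is $o(1)$. The $j$-th neighborhood has mass at least $\bar c_j-o(1)$, hence equal to $\bar c_j+o(1)$. As $\rho$ is arbitrary,
\begin{equation}\label{orb}
\Big\|u(t)-\sum_j\bar c_je^{-|\cdot-\xi^j_n(t)|}\Big\|_*=o(1)\qquad\text{for }t\in I_n,\ n<N .
\end{equation}
In particular $\xi^j(N)-\xi^j(N-1)=\bar c_j+o(1)$. This proves \eqref{gap} for $n=N$ when $\eps$ is small. Therefore \eqref{orb} holds for all $n$, which is the first assertion.

Now fix $v\in(\bar c_K/3,\bar c_K/2)$ different from all the $c_j$. By \eqref{res1} and \eqref{orb}, for large $t$ the functions
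\[
\sum_{c_j>v}c_je^{-|x-x_j(t)|}\qquad\text{and}\qquad\sum_{j=1}^K\bar c_je^{-|x-\xi^j(t)|}
\]
differ by $o(1)$ uniformly on $x>vt$. Each is a sum of widely separated peaks which lie in this region, are higher than $v$, and are ordered by height. So the two sums have the same number of terms, and $c_j=\bar c_j+o(1)$ for $j\le K$.\qed

\vspace{3mm}
To prove Corollary \ref{cor1} we need the behavior of finitely many peakons. If $\mu_0$ consists of $K$ atoms, then \eqref{lag} gives $\mu_t=\sum_{j=1}^Kp_j(t)\delta_{X_j(t)}$ with $X_1>\dots>X_K$, where $p_j>0$ now denotes the mass of the $j$-th atom.

\begin{lemma}\label{multi}
As $t\to\infty$, $X_j-X_{j+1}\to\infty$ and $p_j\to\bar c_j$, where $\bar c_1>\dots>\bar c_K>0$.
\end{lemma}

\begin{proof}
By \eqref{sdot} the sums $p_1+\dots+p_j$ are nondecreasing. So the limits $\bar c_j$ exist, $\bar c_1>0$, and $AB$ is integrable in time along each $X_j$.

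Suppose that $\bar c_{j-1}>0$, and let $d=X_{j-1}-X_j$. With $A$ and $B$ evaluated at $X_j$ we have $\dot d=(1-e^{-d})(e^dB-A)$, that is,
\[
\frac{d}{dt}\log(1-e^{-d})=B-e^{-d}A .
\]
Since $e^{-d}\le B/p_{j-1}$, the last term is integrable. The logarithm is negative, so $B$ is integrable, and hence so is $e^{-d}$. As $|\dot d|\le1$, it follows that $d\to\infty$. Also $\dot p_j\ge-\beta Bp_j$, so $\bar c_j>0$. By induction these facts hold for all $j$. In particular $\dot X_j-p_j$ is integrable, and $\bar c_j\ge\bar c_{j+1}$.

Suppose that $\bar c_i=\dots=\bar c_l=c$ is a maximal block of equal limits, with $i<l$. Its interaction with the other atoms is $O(e^{-\theta t})$ for some $\theta>0$. Hence $\dot p_i\ge-Ce^{-\theta t}$ and $\dot p_l\le Ce^{-\theta t}$. Integrating from $t$ to $\infty$ we get $p_i-p_l\le Ce^{-\theta t}$. Then $X_i-X_l$ is bounded above, a contradiction.
\end{proof}

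\head{Proof of Corollary \ref{cor1}.}
\vspace{2mm}

Fix $\theta>0$ and a nonzero multi-peakon $u_0\in Y$. By Lemma \ref{multi}, at a large time $T$ its solution satisfies the hypothesis of Theorem \ref{thm2} with $\eps/2$ in place of $\eps$, and $\sum\bar c_j=M$. The map $u_0\mapsto u(T)$ is continuous on $Y$. Indeed, Theorem A2 gives convergence in $H^1$, and nonnegative functions which converge pointwise, with convergence of the integrals, converge in $L^1$.

Theorem \ref{thm2}, applied from time $T$, now shows that $M-\sum_jc_j\le(K+1)\theta$ on a neighborhood of $u_0$. The multi-peakons are dense in $Y$ and $\theta$ is arbitrary. So for each $n$ the inequality $M-\sum_jc_j<1/n$ holds on an open dense set, and Baire's theorem finishes the proof.\qed

\head{Proof of Corollary \ref{cor2}.}
\vspace{2mm}

Suppose that $\mu_0((x_0,\infty))=0$. Along the characteristic from $x_0$ we have $s=0$. By \eqref{GA} and \eqref{d1}, along it,
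\[
u=A\ge G/\beta_+\ge G(x_0,0)/\beta_+>0 .
\]
So $u$ is bounded below on a curve whose speed is bounded below. By \eqref{res1}, the sequence $(c_j)$ is not empty.

Whenever this is the case, $u(x_1(t)+\cdot,t)\to c_1e^{-|\cdot|}$ locally uniformly. The limit belongs neither to $H^{3/2}(\R)$ nor to $C^1(\R)$. By weak compactness and the Arzel\`a-Ascoli theorem, neither of the two norms can stay bounded along a sequence of times tending to infinity. The bound in $H^\sigma(\R)$, $\sigma<3/2$, follows from $|\widehat u(\zeta,t)|\le CM/(1+\zeta^2)$.\qed

\section{Inelastic collisions}

\head{Proof of Theorem \ref{thm3}.}
\vspace{2mm}

Consider three atoms of total mass one. Put
\[
s_1=p_1,\qquad s_2=p_1+p_2,\qquad X_i-X_{i+1}=\lambda d_i\quad(i=1,2),
\]
with initial values of $s_i$ and $d_i$ independent of $\lambda$. By Lemma \ref{multi} and its mirror image, the largest speeds $c^\pm$ as $t\to\pm\infty$ satisfy
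\[
1-c^+=\lim_{t\to\infty}L_\beta(X_1(t),t),\qquad1-c^-=\lim_{t\to-\infty}R(X_3(t),t).
\]
As $\lambda\to0$, the solution converges on bounded time intervals to that of
\begin{equation}\label{limit}
\dot s_i=\beta s_i(1-s_i),\qquad\dot d_i=(2s_i-1)d_i .
\end{equation}
This system has the first integrals
\[
f_i=d_i\big(s_i(1-s_i)\big)^{1/\beta},\qquad\rho=\Big(\frac{s_1(1-s_2)}{s_2(1-s_1)}\Big)^{1/\beta},
\]
which can take any values $f_1,f_2>0$ and $\rho\in(0,1)$.

For fixed $T$, the quantity $\lambda^{-\beta}L_\beta(X_1(T),T)$ converges to the value at time $T$ of
\[
(s_2-s_1)d_1^\beta+(1-s_2)(d_1+d_2)^\beta
\]
along \eqref{limit}. As $T\to\infty$ one has $s_i\to1$, and this value tends to
\[
\Phi(f_1,f_2)=(1-\rho^\beta)f_1^\beta+(\rho f_1+f_2)^\beta .
\]

To exchange the two limits, take $T$ large and then $\lambda$ small, so that $1-p_1(t)\le1-p_1(T)$ is small for all $t\ge T$. The mirror image of \eqref{d5} with $d=\infty$ gives, along $X_1$ and for $t\ge T$,
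\[
\dot Q_-\le-\big(\beta_-p_1-C(1-p_1)\big)Q_-\le-\beta_-Q_-/2 .
\]
Moreover $Q_-\le2(1-p_1)L_\beta$. By \eqref{d1}, the total decrease of $L_\beta$ after time $T$ is therefore at most $C(1-p_1(T))L_\beta(X_1(T),T)$. Letting $\lambda\to0$ and then $T\to\infty$, we find that $\lambda^{-\beta}(1-c^+)\to\Phi(f_1,f_2)$.

The symmetry $(x,t)\mapsto(-x,-t)$ fixes $\rho$ and exchanges $f_1$ with $f_2$. Hence
\[
\lim_{\lambda\to0}\lambda^{-\beta}(c^--c^+)=\Phi(f_1,f_2)-\Phi(f_2,f_1).
\]
As $f\to0$,
\[
\Phi(1,f)-\Phi(f,1)=\beta(\rho^{\beta-1}-\rho)f-(1-\rho^\beta)f^\beta+O(f^2).
\]
If $\beta<1$ the second term dominates. If $\beta>1$ and $\beta\ne2$, the first term is nonzero and dominates. In either case $c^+\neq c^-$ for suitable small $f$ and $\lambda$.\qed

\end{document}
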